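\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the exact Hofer size of bounded area--preserving flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Results and discussion}

Throughout, $(M,\omega)$ is a connected open surface of infinite area, and all
Hamiltonians have compact support. We denote the flow of $H$ by $\varphi_H^t$.
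Hofer's norm on $\Ham_c(M)$ is
\[ \|\varphi\|=\inf\Big\{\int_0^1(\max H_t-\min H_t)\,dt\ \Big|\
\varphi_H^1=\varphi\Big\}. \]
For autonomous $H$ put $r_H(t)=\|\varphi_H^t\|$ and
$\mu(H)=\lim_{t\to\infty}r_H(t)/t$.

Polterovich and Siburg \cite{PS} proved that $r_H$ is bounded if $\{H\ne0\}$ is
contractible in $M$, and that it grows linearly otherwise. They also found the
slope:
\[ \mu(H)=c_+(H)-c_-(H),\qquad c_+(H)=\sup_L\min_LH,\quad
c_-(H)=\inf_L\max_LH. \]
Here $L$ runs over the non--contractible circles, and $c_\pm=0$ if $M$ is a
plane. (Circles are always smoothly embedded.) In the bounded case their
argument gives only an upper bound, namely $16$ times the area of the filled
support of $H$.

In this note we determine the exact asymptotic value in the bounded case, and
we extend the dichotomy to a class of time--dependent Hamiltonians. A
contractible circle $\gamma$ bounds a unique disc $D(\gamma)$. For a relatively
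compact open set $U$ which is contractible in $M$, set
\[ A(U)=\sup\{\area D(\gamma)\mid\gamma\subset U\text{ a circle}\},
\qquad A(\emptyset)=0 . \]
Define $A(H)=A(\{H>c_+(H)\}\cup\{H<c_-(H)\})$. In the bounded case this is the
largest area of a component of $\{H\neq0\}$ with its holes filled in. An
\emph{infinite nest} is a sequence of circles with
$\gamma_i\subset\operatorname{int}D(\gamma_{i+1})$ on which $H$ is alternately
positive and negative. There is no such nest if $H$ does not change sign, or if
$\{H\ne0\}$ has finitely many components.

\begin{thm}\label{main}
Let $H$ be autonomous.
\begin{itemize}
\item For every $t\ge0$ we have $\mu(H)\,t\le r_H(t)\le\mu(H)\,t+2A(H)$.
\item If $\{H\ne0\}$ is contractible in $M$ and $H$ has no infinite nest, then
\[ \lim_{t\to\infty}r_H(t)=2A(H). \]
\end{itemize}
\end{thm}

The case of cyclic subgroups was left open in \cite{PS}, because there is no
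integral of motion. For a time--periodic $H$ let $U_\pm$ be the set of points at
which $\pm H_t>0$ for some $t$. We call $H$ \emph{unmixed} if
$U_+\cap U_-=\emptyset$. Autonomous Hamiltonians are unmixed, and so are all
non--negative time--periodic ones. The circles of a nest are now required to lie
alternately in $U_+$ and $U_-$.

\begin{thm}\label{cyclic}
Let $H$ be time--periodic and unmixed, $\varphi=\varphi_H^1$, and
$U=U_+\cup U_-$.
\begin{itemize}
\item If $U$ is not contractible in $M$, then $\|\varphi^n\|$ grows linearly.
\item If $U$ is contractible in $M$, then $\|\varphi^n\|\le2A(U)$ for all $n$.
If moreover $H$ has no infinite nest, then $\|\varphi^n\|\to2A(U)$.
\end{itemize}
\end{thm}

Together with Proposition~\ref{shift}, the first theorem yields the optimal
constant in Sikorav's inequality.

\begin{cor}
Let $D\subset M$ be a closed disc. The diameter of
$\Ham_c(\operatorname{int}D)$ with respect to the Hofer metric of $M$ is exactly
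$2\area D$.
\end{cor}

Sikorav \cite{Sik} (see also \cite[Sect.~5.6]{HZ}) bounded this diameter in the
plane by $16\area D$. Khanevsky and Ziltener \cite{KZ} lowered the constant to
$8$, and lower bounds for such relative diameters were studied in \cite{SZ}. On
the sphere, Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS} proved
the dichotomy with the bound $19\area(S^2)$.

Our upper bounds come from a form of Sikorav's commutator trick; compare
\cite{BIP,BFPS}. The new part is the lower bound, which the spectral norm cannot
provide. Indeed, if $H\ge0$ is supported in a disc of area $A$ in the plane,
then Viterbo's norm of $\varphi_H^t$ is at most $A$ \cite{Vit}; see \cite{AAC}
for the spectral diameter. As far as we know, the limit of $r_H$ had not been
computed for any non--trivial bounded flow.

The lower bound also gives information at finite times. Suppose that
$0\le H\le1$ is supported inside a disc of area $A$ and equals $1$ on a disc of
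area $a$. Then Propositions~\ref{shift} and~\ref{surface} give
\[ \min(t,2a)-(A-a)\le r_H(t)\le\min(t,2A). \]
So for a steep plateau the ``phase transition'' discussed in \cite{PS} occurs at
$t\approx2A$.

Here is the idea of the lower bound. Split the length of a competing path into a
positive part $p$ and a negative part $c$. Both ends of the path are the
identity on a wide annulus around the disc. In the sheaf--theoretic sense, the
whole path therefore preserves this annulus up to an error $c$. We deduce that
it commutes with the twist along the boundary of the disc, up to the same error.
As a result, a certain class is killed by the operator $\Delta$ which comes from
rotating the plane. A computation shows that this is impossible unless $p+c$ is
almost $2A$. The guiding picture is that the path behaves as if it lived on a
sphere of area $A+c$, where discs of more than half the area are rigid
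\cite{EnP}. The operator $\Delta$ plays the role of the first order term in the
deformation from the disc to the sphere, cf.\ \cite{BSV}. This picture is not
used in the proof.

Three questions remain open. We do not know whether the limit formula holds in
the presence of an infinite nest; in that case we prove only the upper bound.
When $\mu(H)>0$, we do not know whether the bounded function $r_H(t)-\mu(H)t$
converges. Finally, we do not settle the dichotomy for arbitrary time--periodic
Hamiltonians.

\section{Some properties of discs and of unmixed Hamiltonians}

We collect here the elementary facts needed later. The first ones are taken from
\cite[Sect.~2]{PS}.

\begin{prop}\label{hull}
An open set is contractible in $M$ if and only if every circle in it is. A
compact subsurface with contractible boundary circles lies in a finite union of
pairwise disjoint closed discs, each bounded by one of these circles. The discs
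bounded by the contractible circles in a given compact set all lie in a compact
set; in particular, $A(U)$ is finite.
\end{prop}

\begin{prop}\label{room}
Finitely many pairwise disjoint closed discs in $M$ can be enlarged to pairwise
disjoint closed discs of any prescribed larger areas.
\end{prop}

\begin{proof}
Take a compact connected subsurface $\Sigma$ of very large area which contains
the discs in its interior. Choose disjoint outer collars of the discs. There is
an area form on $\Sigma$ with the same total area which equals $\omega$ near the
discs and near $\partial\Sigma$, and which gives the collars the required areas.
Now apply Moser's theorem on the complement of the discs, which is connected.
\end{proof}

The next statement is a version of the standard trick which makes a
non--negative isotopy positive, cf.\ \cite{EP}.

\begin{prop}\label{positive}
Let $H$ be unmixed and $C\subset U_+$ compact. Then $\varphi_H^1$ is generated
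by a Hamiltonian which equals $H$ outside $U_+$, is non--negative on $U_+$, and
is positive on $[0,1]\times C$.
\end{prop}

\begin{proof}
We first check that $U_+$ is invariant. Let $x\notin U_+\cup U_-$. If
$dH_t(x)=0$ for all $t$, then $x$ is stationary. Otherwise some $\{H_t=0\}$ is,
near $x$, a smooth curve with $U_+$ on one side and $U_-$ on the other. All
$H_s$ vanish on this curve, so the flow is tangent to it. Hence the complement
of $U_+\cup U_-$ is invariant, and so is $U_+$.

Put $\bar H_t=H_t\circ\varphi_H^t$ and $m=\int_0^1\bar H_t\,dt$. If $x\in U_+$
and $m(x)=0$, then the trajectory of $x$ consists of local minima of the $H_t$.
So it is stationary and $H_t(x)=0$ for all $t$, which is absurd. Thus $m>0$ on
$U_+$.

Choose $\chi\ge0$ with compact support in $U_+$ and positive on
$\bigcup_t(\varphi_H^t)^{-1}(C)$. Let $m_0>0$ be the minimum of $m$ on its
support, and set
\[ S_t=\chi\int_0^t(1-\bar H_s/m)\,ds. \]
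Since $S_0=S_1=0$, the maps $\lambda_t=\varphi^1_{\delta S_t}$ form a loop. It
is generated by
$L_t=\delta\int_0^1\dot S_t\circ\varphi^{-u}_{\delta S_t}\,du$. The path
$\varphi_H^t\lambda_t$ is generated by
$(\bar H_t+L_t)\circ(\varphi_H^t)^{-1}$.

Let $\delta>0$ be small. At points where $\bar H_t\le m_0/2$, the integrand
defining $L_t$ is non--negative, and it is positive at $u=0$ if $\chi>0$. At all
other points $\bar H_t+L_t>0$, because $L_t=O(\delta)$.
\end{proof}

\section{An upper bound via shifting discs}

In this section we prove the upper bounds of Theorems~\ref{main}
and~\ref{cyclic}, and the first statement of Theorem~\ref{cyclic}.

\begin{prop}\label{shift}
Let $X$ be a finite union of pairwise disjoint closed discs, each of area at
most $A$. If $\varphi$ is generated by a Hamiltonian supported in the interior
of $X$, then $\|\varphi\|\le2A$.
\end{prop}

\begin{proof}
Fix $\epsilon>0$. Choose $\varphi_0=\varphi,\varphi_1,\dots,\varphi_n=
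\mathrm{id}$ along the given isotopy, such that each
$\varphi_i\varphi_{i-1}^{-1}$ is generated by a Hamiltonian supported in $X$
with values in $[-\epsilon,\epsilon]$.

By Proposition~\ref{room}, the discs of $X$ lie in pairwise disjoint symplectic
copies of the rectangle $(-1,n+2)\times(0,A+\epsilon)$. We may assume that each
lies in the cell $(0,1)\times(0,A+\epsilon)$ of its copy. Cut off the
Hamiltonian of the horizontal translation in every rectangle. This gives a map
$\theta$ with $\|\theta\|\le A+\epsilon$ such that
$X,\theta X,\dots,\theta^nX$ are pairwise disjoint.

For $\Theta=\prod_{i=0}^n\theta^i\varphi_i\theta^{-i}$ we have
\[ \Theta\theta\Theta^{-1}\theta^{-1}
=\varphi\cdot\prod_{i=1}^n\theta^i\varphi_i\varphi_{i-1}^{-1}\theta^{-i}. \]
The left side has norm at most $2\|\theta\|$. The last product has norm at most
$2\epsilon$, since its factors have disjoint supports. Hence
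$\|\varphi\|\le2A+4\epsilon$.
\end{proof}

By Proposition~\ref{hull}, it follows that
\begin{equation}\label{inU}
\|\varphi_F^t\|\le2A(U)
\end{equation}
whenever $F$ has compact support in a relatively compact open set $U$ which is
contractible in $M$.

\begin{proof}[Proof of the first statement of Theorem~\ref{main}]
The left inequality follows from the subadditivity of $r_H$. The set
$U=\{H>c_+\}\cup\{H<c_-\}$ is relatively compact because $c_-\le0\le c_+$
\cite[Sect.~2]{PS}. It is contractible in $M$ by the definition of $c_\pm$ and
Proposition~\ref{hull}.

As in \cite{PS}, let $\rho:\R\to[c_--2\epsilon,c_++2\epsilon]$ be smooth and
equal to the identity on $[c_--\epsilon,c_++\epsilon]$. The functions
$\rho\circ H$ and $H-\rho\circ H$ Poisson commute, and the second one has
compact support in $U$. So \eqref{inU} gives
$r_H(t)\le(\mu(H)+4\epsilon)t+2A(H)$. Let $\epsilon\to0$.
\end{proof}

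For the rest of the paper, an \emph{$\epsilon$--truncation} of $F$ is a
Hamiltonian $\rho\circ F$, where $\rho$ is smooth and non--decreasing, vanishes
near $0$, and satisfies $|\rho(s)-s|\le\epsilon$. Truncation moves $\varphi_F^1$
by at most $2\epsilon$ in Hofer's metric.

\begin{proof}[Proof of Theorem~\ref{cyclic}, except for the limit]
Suppose that $U$ is contractible in $M$. Every truncation of $H$ has compact
support in $U$. So \eqref{inU} gives $\|\varphi^n\|\le2A(U)+2n\epsilon$ for all
$\epsilon>0$.

Otherwise $U$ contains a non--contractible circle $L$. Replacing $H_t$ by
$-H_{-t}$ if necessary, we may assume $L\subset U_+$. By
Proposition~\ref{positive}, $\varphi$ is generated by some $H'$ which is
positive on $[0,1]\times L$. Choose an autonomous $F\le H'$ which is positive on
$L$.

Let $d_+(\psi)$ be the infimum of $\int_0^1\max G_t\,dt$ over all $G$ generating
$\psi$. It is shown in \cite[Sect.~4]{PS} that $d_+(\varphi_F^n)\ge nc_+(F)$.
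Since $\varphi^{-n}\varphi_F^n$ is generated by a non--positive Hamiltonian, we
obtain
\[ \|\varphi^n\|\ge d_+(\varphi^n)\ge d_+(\varphi_F^n)\ge n\min_LF. \qedhere \]
\end{proof}

\section{Reducing the lower bound to the plane}

Let $z=\pi(x^2+y^2)$ be the area coordinate on the standard plane. The limits in
Theorems~\ref{main} and~\ref{cyclic} follow from the next result, which is
proved in Section~\ref{secproof}. Hamiltonians may depend piecewise smoothly on
time.

\begin{thm}\label{plane}
Let $0<a<A$ and $b>0$. Let $F$ be a Hamiltonian on $\R^2$ which, at all times,
vanishes near $\{A\le z\le10A\}$, is non--negative on $\{a\le z\le A\}$, and is
greater than $b$ on $\{z=a\}$. Then
\[ \|\varphi_F^1\|\ge\min(b,2a)-(A-a). \]
\end{thm}

No assumption is made on $F$ in $\{z<a\}$ or in $\{z>10A\}$. This allows us to
pass to other surfaces.

\begin{prop}\label{surface}
Let $F$ be a Hamiltonian on $M$ supported in the interior of a finite union of
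pairwise disjoint closed discs. Let $D$ be one of them, of area $A$, and let
$D'\subset\operatorname{int}D$ be a closed disc of area $a$. If $F\ge0$ on
$D\setminus D'$ and $F>b$ on $\partial D'$, then
$\|\varphi_F^1\|\ge\min(b,2a)-(A-a)$.
\end{prop}

\begin{proof}
Enlarge $D$ to a disc $\hat D$ of area $11A$ which misses the other discs. By
Moser's argument we can identify the universal cover of $M$ with the standard
plane, in such a way that $D'\subset D\subset\hat D$ lift to the round discs
centred at the origin.

Let $G$ generate $\varphi_F^1$. The group $\Ham_c(M)$ is simply connected (see
\cite[Sect.~4]{PS}), so there is a homotopy $G^u$ from $G^0=F$ to $G^1=G$ with
constant time--$1$ map. Lift the $G^u$ to the plane. Multiply them by a cut--off
function with values in $[0,1]$ which equals $1$ near all trajectories starting
in the round disc $\hat D$. Denote the resulting Hamiltonians by $\hat G^u$ and
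their time--$1$ maps by $\psi_u$. Then $\|\psi_1\|$ is at most the length of
$G$.

The path $\theta_u=\psi_0^{-1}\psi_u$ is generated by $L_u\circ\theta_u^{-1}$,
where
\[ L_u=\int_0^1\partial_u\hat G^u_t\circ\varphi^t_{\hat G^u}\,dt . \]
On $\hat D$ this function agrees with the analogous function on $M$. The latter
is constant and compactly supported, hence zero. It follows that
$\psi_1=\psi_0\theta_1$ is generated by a Hamiltonian which equals $F$ on
$\hat D$. Apply Theorem~\ref{plane} to it.
\end{proof}

\begin{proof}[Proof of the limits in Theorems~\ref{main} and~\ref{cyclic}]
Put $A=A(U)$, where $U=\{H\neq 0\}$ in the autonomous case. We may assume
$U\ne\emptyset$. Start with any circle in $U$. As long as it is enclosed by a
circle of the opposite sign, replace it by that circle. This process stops
because there is no infinite nest. So we find a circle $\gamma\subset U$ which
is enclosed by no circle of the opposite sign, with $a=\area D(\gamma)$ as close
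to $A$ as we like. We may assume $\gamma\subset U_+$.

Fix $\epsilon>0$. For large $n$, Proposition~\ref{positive} shows that
$\varphi^n$ is generated by a Hamiltonian which is non--negative on $U_+$,
non--positive on $U_-$, zero elsewhere, and greater than $2A+\epsilon$ on
$\gamma$. In the autonomous case the same holds for $\varphi_H^t$ with $t$ large
and real. Let $F$ be an $\epsilon$--truncation of this Hamiltonian. Its support
lies in the interior of a compact subsurface $\Sigma\subset U$.

Cover $\Sigma$ by disjoint discs as in Proposition~\ref{hull}, and let $D$ be
the one containing $\gamma$. Then $\area D\le A$. Let $\Sigma'$ be the union of
those components of $\Sigma\cap U_-$ which lie in $D\setminus D(\gamma)$. No
boundary circle of $\Sigma'$ encloses $\gamma$. Hence these circles bound discs
in $D\setminus D(\gamma)$, of area at most $A-a$.

Write $F=F_1+F_2$, where $F_2$ is the part of $F$ supported in $\Sigma'$.
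Proposition~\ref{shift} gives $\|\varphi_{F_2}^1\|\le2(A-a)$. Since $F_1\ge0$ on
$D\setminus D(\gamma)$, Proposition~\ref{surface} gives
$\|\varphi_{F_1}^1\|\ge2a-(A-a)$. The supports of $F_1$ and $F_2$ are disjoint,
so
\[ \|\varphi^n\|\ge2a-3(A-a)-2\epsilon \]
for all large $n$, and likewise for $r_H(t)$. Let $a\to A$ and $\epsilon\to0$.
\end{proof}

\section{Quantizing radial Hamiltonians}

We now set up the sheaf theory needed for Theorem~\ref{plane}. The main result
of this section is Proposition~\ref{hom}.

\paragraph{Notation.}
We use Tamarkin's category \cite{Tam,GS} over $\F=\mathbb Z/2$, in its stable
$\infty$--categorical form \cite{KSZ}. For a manifold $X$, the category $\cT(X)$
consists of the complexes of sheaves $\cF$ on $X\times\R_t$ with
$\cF*\F_{[0,\infty)}\cong\cF$. The product $\otimes$ is pointwise in $X$ and
convolution in $t$, and $\int$ denotes direct image with compact support. We
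write $\cF(\lambda)$ for the translate of $\cF$ by $\lambda$ in $t$. For
$\lambda\ge0$ there is a natural morphism
$\tau=\tau_\lambda:\cF\to\cF(\lambda)$.

For $S\subset X$ locally closed and $f$ continuous, let $E_S(f)$ be the constant
sheaf on $\{x\in S,\ t\ge f(x)\}$, and let $E(f)=E_X(f)$. Then
$E_S(f)\otimes E_{S'}(f')=E_{S\cap S'}(f+f')$. There is a natural morphism
$E(f)\to E(f')$ when $f\le f'$, and in general
\begin{equation}\label{basic}
\Hom^*(E(f),E(f'))=H^*(X,\{f>f'\}).
\end{equation}

A morphism $g:\cF\to\cF'$ is an \emph{$r$--isomorphism} if there is
$g':\cF'\to\cF(r)$ such that both composites equal $\tau_r$. The numbers $r$ add
under composition. If an $r$--isomorphism is zero, then $\tau_r$ vanishes on its
source.

Objects of $\cT(\R\times\R)$ are called \emph{kernels}. We write their
composition as a product, with unit $\one$. A \emph{chain} is a diagram of
kernels $\K=(K_0\to\dots\to K_n)$. In the $\infty$--category of chains there is
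a long exact sequence
\begin{multline}\label{les}
\prod\Hom^{j-1}(K_i,K_i')\to\prod\Hom^{j-1}(K_{i-1},K_i')
\xrightarrow{\ \partial\ }\Hom^j(\K,\K')\\
\to\prod\Hom^j(K_i,K_i')\to\prod\Hom^j(K_{i-1},K'_i).
\end{multline}

\paragraph{Hamiltonian diffeomorphisms.}
By \cite{GKS} and \cite[Sect.~5]{AI}, every $\psi\in\Ham_c(\R^2)$ has an
invertible kernel $K_\psi$, and $K_{\psi\psi'}\cong K_\psi K_{\psi'}$. We fix
signs so that a constant Hamiltonian $\lambda$ would be quantized by
$\one(\lambda)$. The stability theorem of Asano and Ike \cite[Sect.~5]{AI}, in
the form given by its proof, reads as follows.
\begin{itemize}
\item[(S)] If $G$ generates $\psi$, $p>\int_0^1\max G_t\,dt$ and
$c>-\int_0^1\min G_t\,dt$, then there is a $(p+c)$--isomorphism
$K_\psi\to\one(p)$.
\end{itemize}

\paragraph{Rotations.}
Consider a smooth family of Lagrangian subspaces of $T^*V$, where $V$ is a
vector space, over a contractible base. Locally on the base choose generating
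quadratic forms $q(v,w)$ and form $\int E(q)\,dw$. Up to a degree shift, the
result depends only on the Lagrangians. Indeed, Tamarkin's Fourier transform is
an equivalence \cite{Tam}. After a fixed shear and Fourier transform the
Lagrangians are locally graphs, and completing the square turns the integral
into some $E(q')[k]$. By \eqref{basic}, the sheaf $E(q')$ has no automorphism
other than the identity and no self--extensions of negative degree. So the local
objects glue to a \emph{Gaussian} object, unique up to a shift, and isomorphisms
between Gaussian objects are unique. Composition of Gaussian kernels corresponds
to composition of linear symplectic maps.

Let $\cR_\theta$, $\theta\in\R$, be the Gaussian family of the flow of $z$,
normalized by $\cR_0=\one$. This is Chiu's quantization of the harmonic
oscillator \cite{Chiu}. Define the Weyl symbol of a kernel by
\[ \sigma K(x,y)=\int K(x+v/2,\,x-v/2)\otimes E(-yv)\,dv. \]
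It is a partial Fourier transform, hence an equivalence from kernels to
$\cT(\R^2)$. The following isomorphisms hold in families. In each case the two
sides are Gaussian, or are given by Gaussian kernels, with the same Lagrangians,
and they agree when the angles are zero.
\begin{itemize}
\item $\cR_\theta\cR_{\theta'}\cong\cR_{\theta+\theta'}$.
\item $\sigma\cR_\theta\cong E(\pi^{-1}\tan(\pi\theta)\,z)$ for $|\theta|<1/2$.
\item $\sigma(\cR_\theta^{-1}K\cR_\theta)$ is the pull--back of $\sigma K$ under
the rotation by $2\pi\theta$, naturally in $K$.
\end{itemize}

By the second formula, $\int_{\R^2}\sigma\cR_\theta$ is $E(0)[-2]$ for
$-1/2<\theta\le0$ and $E(0)$ for $0<\theta<1/2$. For $\theta\notin\mathbb Z$ it
is the integral of a non--degenerate form, so it is locally constant in
$\theta$. Since $\cR_1$ is a shift of $\one$, we conclude that
$\cR_1\cong\one[2]$. Sheaves on a line have no higher extensions, and so
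\begin{equation}\label{trace}
\int_{\R^2}\sigma\cR\cong\bigoplus_{k\in\mathbb Z}E_{(k,k+1]}(0)[2k]
\quad\text{in }\cT(\R_\theta).
\end{equation}

\paragraph{Functions of $z$.}
The next construction is the one used in \cite{Chiu} to build projectors. For
$\cF\in\cT(\R_z)$ put
\[ \hat\cF=\int\cF\otimes E(-\theta z)\,dz\,[1],\qquad
\Phi\cF=\int\cR_\theta\otimes\hat\cF\,d\theta . \]
The Fourier transform turns $\otimes$ into convolution in $\theta$. Hence
$\Phi\cF\cdot\Phi\cF'\cong\Phi(\cF\otimes\cF')$ naturally, and
$\Phi E(\theta z+\lambda)=\cR_\theta(\lambda)$. In particular, each $\Phi E(f)$
is invertible. Kernels of the form $\Phi\cF$ are called \emph{radial}.

\begin{lemma}\label{radial}
For $f\in C_c^\infty(\R)$, the kernel of the time--$1$ map of $f(z)$ is
$\Phi E(f)$.
\end{lemma}

\begin{proof}
The family $\Phi E(sf)$, $s\in\R$, is the integral of
$\cR_\theta\otimes E(sf(z)-\theta z)[1]$ over $(\theta,z)$. Denote covectors by
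stars, and let $z_L$ be the value of $z$ at the point $(x,-x^*/t^*)$ given by
the left variable $x$ of the kernel. On the microsupport of the integrand we
have $s^*=-t^*f(z)$, and $\theta^*=t^*(z-z_L)$ when $t^*>0$.

By the estimate for non--proper direct images \cite[Thm.~1.16]{GS}, every point
of the microsupport of the integral is a limit of such points with
$\theta^*\to0$. It therefore satisfies $s^*=-t^*f(z_L)$, where the right side is
read as $0$ if $t^*=0$. Composing with the inverse of the family from
\cite{GKS}, we get an object with microsupport in $\{s^*=0\}$. It is constant in
$s$, and it equals $\one$ at $s=0$.
\end{proof}

Let $\mathrm{act},\mathrm{pr}:S^1\times\R^2\to\R^2$ be the rotation action and
the projection. By the uniqueness of isomorphisms between Gaussians,
$\mathrm{act}^*\sigma\cR\cong\mathrm{pr}^*\sigma\cR$. So the same holds for
$\sigma\Phi\cF$, naturally in $\cF$. For $g\in\Hom^j(\Phi\cF,\one(\lambda))$ we
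can thus define $\Delta g\in\Hom^{j-1}(\Phi\cF,\one(\lambda))$ by
\[ \mathrm{act}^*g=g\otimes1+\Delta g\otimes e, \]
where $e$ generates $H^1(S^1)$. The operator $\Delta$ is natural in $\cF$.

For a radial kernel $K$ the family $\cR_\theta^{-1}K\cR_\theta$ is constant.
Hence there is a unique isomorphism $K\cR\cong\cR K$ which is the identity at
$\theta=0$. It is natural with respect to all morphisms between radial kernels,
because pull--back along $\R_\theta$ is fully faithful. Integrating it gives
isomorphisms
\[ \chi_Z:KZ\cong ZK,\qquad Z=\Phi\cF, \]
natural in the radial kernel $K$ and in $\cF$. They extend to chains of radial
kernels, and $\chi_\one$ is the identity.

For $Z=\cR_{-1}=\one[-2]$, the isomorphism $\chi_Z$ is the monodromy of the
family $\mathrm{act}^*\sigma K$ around $S^1$. It is the identity on every single
radial kernel, but not on every chain. For a chain
$\G=(g:\Phi\cF\to\one(\lambda))$, the definition of $\Delta$ says that
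\begin{equation}\label{mono}
\chi_{\cR_{-1}}=\mathrm{id}+\partial(\Delta g)\quad\text{on }\G,
\end{equation}
with $\partial$ as in \eqref{les}.

\begin{prop}\label{hom}
Let $J$ be an open interval, $f$ a continuous function, and
$S_m=\{z\in J\mid z\ge0,\ f(z)+mz>\lambda\}$. Then
\[ \Hom^j(\Phi E_J(f),\one(\lambda))
=\prod_{m\in\mathbb Z}H^{j+2m}(S_{m+1},S_m). \]
Shrinking $J$, decreasing $f$ and increasing $\lambda$ correspond to restriction
maps. In degree $0$, the operator $\Delta$ is the connecting homomorphism
$H^0(S_1,S_0)\to H^1(S_2,S_1)$.
\end{prop}

\begin{proof}
We have $\Hom(K,\one)=\Hom(\int_{\R^2}\sigma K,E(0))[-2]$. So \eqref{trace} and
Verdier duality in $\theta$ give
\[ \Hom(\Phi\cF,\one)=\Hom(\hat\cF,\mathcal O),\qquad
\mathcal O=\bigoplus_kE_{[k,k+1)}(0)[-2k-1]. \]
The sum is locally finite. Computing stalks, we see that $E_{[k,k')}(0)[1]$ is
the Fourier transform of the cone of
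$E_{[0,\infty)}(kz)\to E_{[0,\infty)}(k'z)$. Taking $k=-m-1$ and $k'=-m$, we
obtain the formula from \eqref{basic}.

By Yoneda's lemma, $\Delta$ is given by a morphism
$\mathcal O\to\mathcal O[-1]$. For degree reasons its only components lie in the
groups
\[ \operatorname{Ext}^1(\F_{[k,k+1)},\F_{[k-1,k)})=\F . \]
The non--zero class is the extension $\F_{[k-1,k+1)}$, which yields the
connecting homomorphism of the triple. So it suffices to show that every
component is non--zero.

Take $\hat\cF=E_{[k,k+1/4)}(0)$. Only the summands $k$ and $k-1$ of $\mathcal O$
contribute to $\Hom(\hat\cF,\mathcal O)$. The formula for $\sigma\cR_\theta$
shows that $\sigma\Phi\cF$ is the constant sheaf on $\{0\le t<z/\pi\}$, shifted
by $2k$. This sheaf has only one equivariant structure. Hence
$\Hom^*(\Phi\cF,\one)=H^{*-2k}(\R^2\setminus0)$, and $\Delta$ is induced by the
rotation of $\R^2\setminus0$. It is therefore non--zero.
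\end{proof}

For a closed interval $I$, let $N_I=\Phi E_I(0)$, and let $\eta:\one\to N_I$ be
the natural morphism.

\begin{lemma}\label{annulus}
Let $I=[r,r']$ with $0<r\le r'$, and let $0\le\lambda<r'$. Then
$\Hom^*(\one,N_I(\lambda))$ and $\Hom^*(N_I,N_I(\lambda))$ are one--dimensional
and concentrated in degree $0$. They are generated by $\tau\eta$ and $\tau$,
respectively.
\end{lemma}

\begin{proof}
Since $N_I\eta$ and $\eta N_I$ are isomorphisms, composition with $\eta$
identifies the two groups. Put $f_k=k\dist(\cdot,I)$ for a positive integer $k$.
The fibre of $\Phi E(f_k)\to N_I$ is
\[ \Phi E_{(-\infty,r)}(kr)[-2k]\ \oplus\ \Phi E_{(r',\infty)}(-kr')[2k]. \]
The Fourier transform of $E_{(-\infty,r)}(0)$ is supported in $\{\theta\le0\}$,
where $\cR$ is bounded below in degree. That of $E_{(r',\infty)}(0)$ is
supported in $\{\theta\ge0\}$, where $\cR$ is bounded above. So the fibre does
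not contribute in a given degree $j$ once $k$ is large, and then
\[ \Hom^j(\one,N_I(\lambda))=\Hom^j(\Phi E(-f_k),\one(\lambda)). \]
In Proposition~\ref{hom}, the set $S_m$ is empty for $m\le0$ and is an interval
containing $r'$ for $m\ge1$. Thus the group is $\F$ in degree $0$, and the maps
$\tau$ are isomorphisms. In particular $N_I\ne0$, which implies $\eta\ne0$.
\end{proof}

\section{A lower bound via sheaves}\label{secproof}

In this section we prove Theorem~\ref{plane}. Put $R=10A$ and $N=N_{[A,R]}$, and
assume that the estimate fails. Then $\psi=\varphi_F^1$ is generated by some $G$
for which there are numbers $p>\int_0^1\max G_t\,dt$,
$c>-\int_0^1\min G_t\,dt$ and $\epsilon>0$ such that $h=p+c$ satisfies
\begin{equation}\label{short}
h+2\epsilon<\min(b,2a)-(A-a).
\end{equation}
In particular $h+2\epsilon<2A$. Choose $f\in C_c^\infty(\R)$ with $f(z)\le F_t$
for all $t$, such that $f=0$ near $[A,R]$, $f\ge0$ on $[a,A]$, and $f(a)>b$. We
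need two lemmas, whose proofs come at the end.

\begin{lemma}\label{chain}
There is a chain $\K$ of invertible kernels from $K_0=\Phi E(f)$ to
$K_n=\one(p)$ whose arrows $g_i:K_{i-1}\to K_i$ are $\epsilon$--isomorphisms,
and such that each $Ng_i$ is an $h_i$--isomorphism with $\sum h_i=h$.
\end{lemma}

\begin{lemma}\label{rigid}
Let $P,Q$ be kernels such that $\Hom^{-1}(P,Q(\epsilon))=0$ and $\tau_\epsilon$
is injective on $\Hom^0(P,Q)$. Let $d$ be a morphism of chains $\K P\to\K Q$ or
$P\K\to Q\K$. If $d$ vanishes on the last term, then $\tau_\epsilon d=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{plane}]
Let $g=g_n\cdots g_1$, and let $\G$ be the chain $(g:K_0\to K_n)$. Both of its
terms are radial, unlike the intermediate terms of $\K$. Put $l=c+\epsilon$. The
argument has four steps.

\medskip
1) \emph{The chain preserves the annulus up to the error $l$.}
Choose $g_i':NK_i\to NK_{i-1}(h_i)$ inverse to $Ng_i$ up to $\tau$, and put
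$t_i=h_1+\dots+h_i$. Let $\N$ be the chain with terms $N(t_i)$ and arrows
$\tau$. Since $NK_0\cong N$ and $NK_n=N(p)$, we have morphisms
\begin{align*}
u_i&=g_1'\cdots g_i'\circ\eta K_i:\ K_i\to N(t_i),\\
v_i&=g_{i+1}'\cdots g_n':\ N(t_i)\to NK_i(c).
\end{align*}
They commute with the arrows of the chains. By \eqref{les} they lift to
morphisms $u:\K\to\N$ and $v:\N\to N\K(c)$.

On the last term, $vu$ is $\eta$ followed by an $h$--isomorphism. By
Lemma~\ref{annulus} it is non--zero, and hence equal to $\tau\eta$. Apply
Lemma~\ref{rigid} with $P=\one$ and $Q=N(c)$ to the difference
$vu-\tau\circ\eta\K$. After replacing $v$ by $\tau_\epsilon v$, we get
\begin{equation}\label{factor}
vu=\tau\circ\eta\K:\ \K\to N\K(l).
\end{equation}

\medskip
2) \emph{The chain commutes with a twist up to the same error.}
Define
\[ Y=\Phi E_{(-\infty,R)}(\min(0,A-z)),\qquad
Z=Y\oplus\Phi E_{(R,\infty)}(0). \]
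There is a triangle $Z\to\one\xrightarrow{q}C$, where $C$ is the image under
$\Phi$ of the cone of $E_{[A,R)}(A-z)\to E_{[A,R]}(0)$. Since this cone is
supported on $[A,R]$, the morphism $C\eta:C\to CN$ is an isomorphism. The chain
$\N$ is radial, so we can form the composite
\[ \nu:\ \K C\xrightarrow{uC}\N C\xrightarrow{\chi_C}C\N
\xrightarrow{Cv}CN\K(l)\cong C\K(l). \]
The naturality of $\chi$ in $\cF$ gives $\chi_C\circ\N q=q\N$. Together with
\eqref{factor} this shows that $\nu\circ\K q=\tau\circ q\K$. Choose a homotopy
for this square and pass to fibres. We obtain a morphism
\[ \kappa:\K Z\to Z\K(l). \]

We claim that
\begin{equation}\label{canonical}
\kappa=\tau\chi_Z\quad\text{on }\G.
\end{equation}
On $\G$, the naturality of $\chi$ in the kernel gives
$\chi_C\circ uC=Cu\circ\chi_C$. So $\nu=\tau\chi_C$ on $\G$, by \eqref{factor}.
Thus $\kappa$ and $\tau\chi_Z$ are induced by squares with the same sides, and
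only the homotopies could differ. It suffices to check that
$\Hom^{-1}(\G,C\G(l))=0$.

Since $f=0$ on $[A,R]$, we have $CK_0^{-1}\cong C$. By \eqref{les}, it is then
enough to know that $\Hom^j(\one,C(\lambda))=0$ for $j<0$ and
$0\le\lambda\le p+l$. Now $C$ is the cone of a morphism to $N$ from
\[ \Phi E_{[A,R)}(A-z)=\operatorname{fibre}(N\to N_{\{R\}})(A)[-2]. \]
As $p+l+A<R$, the vanishing follows from Lemma~\ref{annulus}. This proves
\eqref{canonical}.

\medskip
3) \emph{The class $\Delta g$ dies.}
Let $T=\Phi E(A-z)=\one(A)[-2]$. As $T$ is a shift of the unit, we identify
$T\K$ with $\K T$. Let $\beta:Y\to T$ be the natural morphism, and extend it by
zero to $Z$. Multiplying by $T^{-1}$ gives
\[ \Hom^*(Y,T(\lambda))
=\Hom^*(\Phi E_{(-\infty,R)}(\min(z-A,0)),\one(\lambda)). \]
For $0\le\lambda<R$, the corresponding sets $S_m$ are empty for $m\le0$ and are
non--empty intervals for $m\ge1$. By Proposition~\ref{hom}, this group is $\F$
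in degree $0$, and the maps $\tau$ are isomorphisms in this range.

Let $d:\K Y\to\K T(l)$ be the difference between the composite
\[ \K Y\to\K Z\xrightarrow{\kappa}Z\K(l)\xrightarrow{\beta\K}T\K(l) \]
and $\tau\circ\K\beta$. By \eqref{canonical}, the naturality of $\chi$ and
\eqref{mono}, the restriction of $d$ to $\G$ is
\[ \tau\circ(\chi_T-\mathrm{id})\circ\G\beta
=\partial\big(\tau\circ(\Delta g)T\circ K_0\beta\big). \]
In particular, $d$ vanishes on the last term. Lemma~\ref{rigid}, with $P=Y$ and
$Q=T(l)$, gives $\tau_\epsilon d=0$.

The map $\partial$ is injective here, by \eqref{les} and because
$\Hom^{-1}(Y,T(l+\epsilon))=0$. Therefore
\[ \tau_{l+\epsilon}\circ(\Delta g)T\circ K_0\beta=0. \]
Multiply this by $T^{-1}$ and restrict to the interval $(a,R)$. Put
$\tilde f=f+\min(z-A,0)$ and $\lambda=p+l+\epsilon=h+2\epsilon$. Let $\tilde g$
be the composite
\[ \Phi E_{(a,R)}(\tilde f)\to\Phi E(f)\xrightarrow{\ g\ }\one(p)
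\xrightarrow{\ \tau\ }\one(\lambda). \]
Since $\Delta$ is natural, we have shown that $\Delta\tilde g=0$.

\medskip
4) \emph{The contradiction.}
Apply Proposition~\ref{hom} with
$S_m=\{z\in(a,R)\mid\tilde f(z)+mz>\lambda\}$. The class $\tilde g$ lies in
$H^0(S_1,S_0)$. As $\Delta\tilde g=0$, it comes from $H^0(S_2,S_0)$.

On $(a,R)$ we have $\tilde f(z)+2z>3a-A>\lambda$ by \eqref{short}, so $S_2$ is
the whole interval. Also $\tilde f(a)>b-(A-a)>\lambda$, so $S_0$ is not empty.
Hence $H^0(S_2,S_0)=0$, and $\tilde g=0$.

Now multiply by $N'=N_{[2A,9A]}$. This turns the first arrow in the definition
of $\tilde g$ into an isomorphism, so $\tau_{c+2\epsilon}\circ N'g=0$. But
$N'g=N'Ng$ is an $h$--isomorphism. Thus $\tau_{h+c+2\epsilon}$ vanishes on $N'$.
Since $h+c+2\epsilon<4A$, this contradicts Lemma~\ref{annulus}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{chain}]
Choose $p'<p$ and $c'<c$ which still satisfy the inequalities in (S). Cut the
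isotopy of $G$ into short pieces and apply (S) to each of them. This gives a
chain of $\epsilon$--isomorphisms from $K_\psi$ to $\one(p')$, whose arrows are
$h_i$--isomorphisms with $\sum h_i=p'+c'$.

It remains to join $\Phi E(f)$ to $K_\psi$. Write $\psi=\varphi_{f(z)}^1\zeta$.
The map $\zeta$ is generated by $(F-f(z))\circ\varphi_{f(z)}^t$, which is
non--negative and vanishes near the annulus $\{A\le z\le R\}$. Cut this isotopy
into $k$ pieces. We may assume that each piece $\theta$ is generated by a
Hamiltonian $L$ with $0\le L\le f_+(z)\le\epsilon/2$, for some
$f_+\in C_c^\infty(\R)$ vanishing on $[A,R]$.

For every small $\delta>0$, property (S) and Lemma~\ref{radial} give
$\epsilon$--isomorphisms
\[ \xi:\one\to K_\theta(\delta),\qquad \xi':K_\theta\to\Phi E(f_+)(\delta). \]
Note that $N\cdot\Phi E(f_+)\cong N$. Both composites of $N\xi$ and $N\xi'$ are
$2\epsilon$--isomorphisms, and both lie in groups isomorphic to
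$\Hom^0(N,N(2\delta))$. By Lemma~\ref{annulus} they are non--zero, hence equal
to $\tau_{2\delta}$. So $N\xi$ is a $2\delta$--isomorphism.

Multiply the morphisms $\xi$ on the right by the kernel of the preceding part of
the isotopy, and on the left by $\Phi E(f)$. We obtain a chain of
$\epsilon$--isomorphisms from $\Phi E(f)$ to $K_\psi(k\delta)$. Since
$N\cdot\Phi E(f)\cong N$, its arrows become $2\delta$--isomorphisms after
multiplication by $N$.

Take $k\delta<\min(p-p',c-c')$ and concatenate the two chains. Finally, append
small morphisms $\tau$ to reach $\one(p)$, and enlarge one of the $h_i$ so that
their sum is $h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rigid}]
We treat $d:\K P\to\K Q$; the other case is symmetric. Since $K_i$ is
invertible, $\Hom^*(K_iP,K_iQ(\lambda))=\Hom^*(P,Q(\lambda))$.

Suppose that the component $d_i$ vanishes. Then $g_iQ\circ d_{i-1}=0$, so
$\tau_\epsilon d_{i-1}=0$, and hence $d_{i-1}=0$. By descending induction all
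components of $d$ vanish. By \eqref{les}, $d$ is then the image under $\partial$
of classes $x_i\in\Hom^{-1}(K_{i-1}P,K_iQ)$.

Since $g_i$ is an $\epsilon$--isomorphism, $\tau_\epsilon x_i$ factors through
an element of $\Hom^{-1}(K_{i-1}P,K_{i-1}Q(\epsilon))$, and this group is zero.
Therefore $\tau_\epsilon d=0$. This completes the proof of Theorem~\ref{plane},
and with it the proofs of Theorems~\ref{main} and~\ref{cyclic}.
\end{proof}

\end{document}
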